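# A Two-Level Certificate and the Exact Worst-Case Rate of the Moment-SOS Hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the worst-case convergence rate of the moment-sum-of-squares hierarchy for polynomial optimization. The known general error bounds at degree $r$ have the form $r^{-c}$, where the exponent deteriorates with the singularities of the constraints. We first isolate two requirements on a certificate that are responsible for this loss. We then meet them at separate levels, in a way that resembles the slack reformulation and two-level design that Sun and Sun introduced for distributed optimization. For every Archimedean problem, the error is $O(\ln^4 r/r^2)$ for Putinar-type certificates and $O(\ln^2 r/r^2)$ for Schmüdgen-type certificates. One problem in three variables shows that both rates are exact, including the powers of the logarithm. Under the linear independence constraint qualification, an augmented Lagrangian multiplier with a fixed penalty removes all logarithms and gives $O(1/r^2)$ for both hierarchies.

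**Keywords** Polynomial Optimization · Positivstellensatz · Sums of Squares · Augmented Lagrangian Method

**Mathematics Subject Classification** 90C23 · 90C22 · 14P10

## 1 Introduction

This paper studies how fast the moment-sum-of-squares (SOS) hierarchy converges on a general compact semialgebraic set. We begin with the hierarchy and the open question about its rate. We then identify two structural requirements that make low-degree certificates hard to build, and these lead to a two-level construction. The section closes with our contributions.

### 1.1 Polynomial Optimization over a Semialgebraic Set

Let $f,g_1,\dots,g_m\in\mathbb R[x]$ with $x\in\mathbb R^n$, and consider

$$
f^*=\min_{x\in S}f(x),\qquad S=\{x: g_i(x)\ge0\ \ \forall i\in[m]\}\neq\emptyset. \tag{1}
$$

Let $\Sigma$ be the cone of sums of squares of polynomials. Put $g_0=1$, and $g_I=\prod_{i\in I}g_i$ for $I\subseteq[m]$. The truncated *quadratic module* and *preordering* are

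$$
Q_r=\Big\{\sum_{i=0}^m\sigma_ig_i:\ \sigma_i\in\Sigma,\ \deg(\sigma_ig_i)\le r\Big\},\qquad
T_r=\Big\{\sum_{I\subseteq[m]}\sigma_Ig_I:\ \sigma_I\in\Sigma,\ \deg(\sigma_Ig_I)\le r\Big\}.
$$

Their unions over $r$ are $Q$ and $T$. Lasserre's hierarchy [Las01] bounds $f^*$ from below by semidefinite programs, with errors

$$
e_r^Q(f)=f^*-\sup\{c: f-c\in Q_r\},\qquad e_r^T(f)=f^*-\sup\{c:f-c\in T_r\}.
$$

We have $0\le e_r^T\le e_r^Q$. By weak duality, upper bounds on these errors also apply to the moment relaxations.

The cone $Q$ is *Archimedean* if $R^2-|x|^2\in Q$ for some $R$. In that case $e_r^Q\to0$ [Put93]. The true speed of convergence has been a basic open question; see the survey [LS24]. General upper bounds decay like $r^{-c}$, with $c$ arbitrarily small for degenerate constraints. The slowest convergence known to us is of order $r^{-2}$ [Ste96].

### 1.2 Two Structural Requirements on a Certificate

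The Krivine–Stengle Positivstellensatz certifies $f-f^*+\epsilon>0$ on $S$ in a degree that does not depend on $\epsilon$. However, it multiplies constraints together, and it multiplies $f-f^*+\epsilon$ by another polynomial. Membership in $Q_r$ allows neither operation.

- **Property 1.** The certificate contains no products of constraints.
- **Property 2.** The certificate contains no denominator.

Earlier general proofs secure both properties at once, by adding a large penalty that makes the objective positive on a simple set containing $S$. That penalty must detect constraint violations of size $\epsilon^{\mathcal L}$, where $\mathcal L$ is a Łojasiewicz exponent. The degree of the certificate is then a power of $\epsilon^{-\mathcal L}$.

Sun and Sun [SS19] faced a similar difficulty with the alternating direction method of multipliers, where the one-level remedy also needs a very large penalty. They add a slack variable, so that an inner level has the structure its analysis needs, and they leave the removal of the slack to multipliers at an outer level. Our construction of positivity certificates has a similar division of labor.

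### 1.3 Summary of Contributions

Firstly, we prove that every Archimedean problem satisfies

$$
e_r^Q=O(\ln^4r/r^2),\qquad e_r^T=O(\ln^2r/r^2)
$$

(Theorem 1). No constraint qualification is needed. The dimension and the singularities affect only the constants, which are uniform over objectives of bounded degree and norm.

Secondly, we prove $e_r^Q=O(1/r^2)$ under the linear independence constraint qualification (Theorem 2). The previous general bound in this setting is $O(r^{-1/10})$. The result covers the hypercube and the simplex.

Thirdly, we give one problem on which $e_r^Q=\Theta(\ln^4r/r^2)$ and $e_r^T=\Theta(\ln^2r/r^2)$ (Theorem 3). Hence Theorem 1 is optimal, a universal $O(1/r^2)$ bound is false, and the two hierarchies have different worst-case rates.

These results concern the dependence on $r$. We do not estimate the constants, which in Theorem 1 come from the Positivstellensatz and may be very large.

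### 1.4 Notation

We write $[m]=\{1,\dots,m\}$ and $|\cdot|$ for the Euclidean norm. For a polynomial $w$, $\|w\|$ is the sum of the absolute values of its coefficients; this norm is submultiplicative. The Chebyshev polynomial of the first kind of degree $N$ is $\mathrm{Ch}_N$. Given $d\ge1$, let

$$
\mathcal N=\{F\in\mathbb R[x]:\ \deg F\le d,\ \|F\|\le1,\ F\ge0\text{ on }S\}.
$$

The letters $C,C_1,C_2$ denote constants that depend only on $g$ and $d$, and $C$ may change from line to line. We often use that $\sigma Q_r\subseteq Q_{r+\deg\sigma}$ for $\sigma\in\Sigma$.

Section 2 reviews earlier work. Section 3 presents the reformulation and the two-level construction, and Section 4 derives the general rates. Section 5 treats regular constraints, Section 6 gives examples, and Section 7 concludes. The longer proofs are in the appendix.

## 2 Related Literature

This section reviews the rates known to us and the sources of our tools. Very recent preprints may be missing.

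### 2.1 Rates on General Sets

The first general rates are due to Schweighofer [Sch04] for $T$ and to Nie and Schweighofer [NS07] for $Q$. Baldi and Mourrain [BM23] obtained the first polynomial rate for $Q$, and improved it with Parusiński [BMP25]. Tran and Toh [TT25] improved the rate for $T$. In Table 1, $\mathcal L\ge1$ is an exponent such that $\operatorname{dist}(x,S)^{\mathcal L}$ is bounded by a multiple of the largest constraint violation. One may take $\mathcal L=1$ under the linear independence constraint qualification (LICQ).

**Table 1.** Upper bounds on the error at degree $r$

| Reference | Setting | Cone | Error |
|---|---|---|---|
| [Sch04] | compact | $T$ | $r^{-c}$ |
| [NS07] | Archimedean | $Q$ | $(\ln r)^{-c}$ |
| [BM23] | Archimedean | $Q$ | $r^{-1/(2.5n\mathcal L)}$ |
| [BMP25] | Archimedean | $Q$ | $r^{-1/(7\mathcal L+3)}$ |
| [TT25] | compact | $T$ | $r^{-1/\mathcal L}$ |
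| [FF21], [Slo22] | sphere, ball | $Q$ | $r^{-2}$ |
| [LS23], [Slo22] | hypercube, simplex | $T$ | $r^{-2}$ |
| [BS24], [GKV25] | hypercube | $Q$ | $r^{-1}$ |
| Theorem 1 | Archimedean | $Q$ | $r^{-2}\ln^4r$ (exact) |
| Theorem 1 | compact | $T$ | $r^{-2}\ln^2r$ (exact) |
| Theorem 2 | Archimedean, LICQ | $Q$ | $r^{-2}$ |

### 2.2 Special Sets and Lower Bounds

The quadratic rates in Table 1 come from polynomial kernels adapted to a symmetric domain. For $Q$ on the hypercube, we also recall a later preprint by the authors of [GKV25] that uses squared kernels to come within logarithmic factors of $r^{-2}$.

The hierarchy converges finitely for generic data [Nie14], so slow convergence requires special instances. Stengle [Ste96] studied $1-x^2$ under the constraint $(1-x^2)^3\ge0$. He showed that the error lies between multiples of $r^{-2}$ and $r^{-2}\ln^2r$, and Henrion [Hen25] showed that it has order $r^{-2}$. Baldi and Slot [BS24] proved a lower bound of order $r^{-8}$ on the hypercube.

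### 2.3 Other Methods Used Here

Removing a denominator with the Archimedean property is a classical step in algebraic proofs of Schmüdgen's theorem [BW01, Mar08]. Our outer level is a quantitative version whose cost is logarithmic in the size of the denominator. Chebyshev multipliers appear in [Ste96, BM23]. The geometrically spaced scales in our slack function follow Newman's rational approximation of $|y|$ [New64].

Section 5 combines Rockafellar's multiplier update for inequalities [Roc73] with the squared-kernel idea of [FF21]. The functional in Section 6 is modeled on positive functionals with rapidly growing moments, such as that of [Fri85].

We use the following standard facts.

- **(F1)** If $Q$ is Archimedean, every polynomial that is positive on $S$ lies in $Q$ [Put93]. If $S$ is compact, then $T$ is Archimedean [Sch91].
- **(F2)** If the polynomial system $u_1\ge0,\dots,u_s\ge0,\ e\ne0$ has no real solution, then $-e^{2k}$ lies in the preordering generated by the $u_i$ for some integer $k\ge0$ [BCR98, Thm 4.4.2].
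- **(F3)** Sets defined by first-order formulas over $\mathbb R$ are semialgebraic. A closed semialgebraic set is a finite union of sets defined by finitely many nonstrict polynomial inequalities [BCR98, Thm 2.7.2].
- **(F4)** A univariate polynomial that is nonnegative on $\mathbb R$ is a sum of squares. One of degree $N$ that is nonnegative on $[0,1]$ equals $s_0+ys_1+(1-y)s_2$, with sums of squares $s_i$ of degree at most $N$ (Markov–Lukács).
- **(F5)** If $\deg p\le r$ and $|p|\le1$ on $[-1,1]$, then $|p(w)|\le\big(|w|+|w^2-1|^{1/2}\big)^r$ for all $w\in\mathbb C$ (Bernstein–Walsh).

## 3 A Key Reformulation and a Two-level Construction

Fix $F\in\mathcal N$ and a small $\epsilon>0$, and put $h=F+\epsilon$. We want a certificate of low degree for $h+\epsilon$. Our starting point is a uniform version of the Positivstellensatz.

**Lemma 1.** *There is an integer $k=k(g,d)\ge0$ such that, for all $F\in\mathcal N$ and $\epsilon\in(0,1]$,*

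$$
p\,h-q=\epsilon^{2k},\qquad p=\sum_I p_Ig_I,\quad q=\sum_Iq_Ig_I, \tag{2}
$$

*where $p_I,q_I\in\Sigma$ have degree and norm at most $C$.*

*Proof.* Write $F_c$ for the polynomial with coefficient vector $c$. The set $\mathcal N$ is compact and semialgebraic. By (F3), it is a finite union of pieces $\{c:w_l(c)\ge0\ \forall l\}$. For each piece, the system

$$
g_i(x)\ge0,\quad w_l(c)\ge0,\quad e\ge0,\quad -(F_c(x)+e)\ge0,\quad e\neq0
$$

has no solution $(x,c,e)$. By (F2), $p\,(F_c+e)-q=e^{2k}$, with $p,q$ in the preordering generated by the $g_i$, the $w_l$ and $e$. Multiplying by even powers of $e$ makes $k$ the same for all pieces. Now substitute the coefficients of $F$ and $e=\epsilon$. The generators $w_l$ and $e$ become nonnegative numbers. All norms are bounded because $(c,e)$ ranges over a compact set. ∎

### 3.1 A Key Reformulation

Identity (2) has neither Property 1 nor Property 2. To separate the two defects, we write the constraints of (1) as

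$$
g_i(x)+\delta-z_i=0,\quad z_i\ge0\quad\forall i\in[m],\qquad \delta=0. \tag{3}
$$

The inner level drops the requirement $\delta=0$ and takes $\delta=4^{-J}$ for an integer $J\ge1$. This leaves room to model the slack $z_i$ by a quotient of sums of squares. Define

$$
a_j(y)=1+\frac{y^2}{4^j\delta^2}\quad(0\le j\le 2J),\qquad U=\prod_{j=0}^{J-1}a_{2j},\qquad V=\prod_{j=0}^{J-1}a_{2j+1}. \tag{4}
$$

**Lemma 2.** *For all $y\in[0,1]$, we have $\tfrac12(y+\delta)\le\delta\,U(y)/V(y)\le2(y+\delta)$.*

*Proof.* The ratios $\rho_j=a_j/a_{j+1}$ lie in $[1,4]$ and do not increase with $j$. Let $\pi_0=\rho_0\rho_2\cdots\rho_{2J-2}=U/V$ and $\pi_1=\rho_1\rho_3\cdots\rho_{2J-1}$. Then $\pi_1\le\pi_0\le4\pi_1$, and

$$
\delta^2\pi_0\pi_1=\delta^2\frac{a_0}{a_{2J}}=\frac{\delta^2+y^2}{1+y^2}\in\Big[\frac{(y+\delta)^2}4,\ (y+\delta)^2\Big].
$$

Hence $(y+\delta)^2/4\le\delta^2\pi_0^2\le4(y+\delta)^2$. ∎

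Thus $\delta U(g_i)/V(g_i)$ matches the slack in (3) within a factor of two. Its nonnegativity needs no constraint, so such slacks can be multiplied freely. The degree spent is only $O(\ln(1/\delta))$, so we can afford to take $\delta$ as small as any fixed power of $\epsilon$.

### 3.2 A Two-level Construction

The inner level removes the products from (2) and keeps a denominator. It uses an integer $\nu=\nu(m)$ and a constant $C_1$, both fixed in Appendix A.1.

**Procedure 1: Inner level**

1. Take $p$ and $k$ from Lemma 1.
2. Let $J\ge1$ be the least integer with $C_14^{-J}\le\epsilon^{2k}/2$, and set $\delta=4^{-J}$.
3. Form $p^\delta=\sum_Ip_I\prod_{i\in I}(g_i+\delta)$ and $W=\prod_{i=1}^mU(g_i)^{2\nu+2}\,V(g_i)$.
4. Return $P=2\epsilon^{-2k}Wp^\delta$ and $B=\max\{1,\|P\|\}$.

We will see that $Ph-1\in Q$. The outer level treats this as a single constraint and dualizes it with a multiplier that depends only on the objective value.

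**Procedure 2: Outer level**

1. Set $j=\lceil\log_4(2B)\rceil$ and $N=1+\lceil\ln(2B)/(2\sqrt\epsilon)\rceil$.
2. Set $\omega(t)=\tfrac12\big(1+(2t)^{2j}\big)$ and $\sigma(t)=\mathrm{Ch}_N(1-2t)^2/B$.
3. Set $\varphi_0(t)=t+\epsilon+\sigma(t)\omega(t)$ and $\varphi_1(t)=\varphi_0(t)-Bt\sigma(t)$.
4. Return the identity

$$
h+\epsilon=\sigma(h)\big(Ph-\omega(h)\big)+\frac PB\,\varphi_1(h)+\Big(1-\frac PB\Big)\varphi_0(h). \tag{5}
$$

The multiplier $\sigma(h)$ is at most $1/B$ where $0\le h\le1$, and it grows geometrically with $N$ where $h\le-\epsilon$. The penalty is therefore large only at points whose objective value is too low.

## 4 Global Convergence Rate

In this section we bound the degree used at each level and combine the two bounds.

**Assumption 1.** The quadratic module $Q$ is Archimedean.

When $S$ is compact, this can be arranged by adding a redundant ball constraint. After rescaling $x$ and the $g_i$, which changes only constants, we may assume

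$$
1-|x|^2\in Q_{r_0}\ \text{ for some } r_0\ge2,\qquad \|g_i\|\le1\quad\forall i\in[m].
$$

The cone $T$ is the quadratic module generated by the products $g_I$. By (F1), it is Archimedean whenever $S$ is compact. Lemma 3 and Proposition 2 below use only the module structure, so they also hold for $T$, with the same normalization.

**Lemma 3.** *Under Assumption 1, $\|w\|\pm w\in Q_{2\deg w+r_0}$ for every $w\in\mathbb R[x]$.*

*Proof.* We have $1-x_i^2\in Q_{r_0}$. The identity $1-x^{2\alpha}x_i^2=x^{2\alpha}(1-x_i^2)+(1-x^{2\alpha})$ and induction give $1-x^{2\alpha}\in Q_{2\deg x^\alpha+r_0}$. Next, $2(1\pm x^\alpha)=(1\pm x^\alpha)^2+(1-x^{2\alpha})$. Sum over the monomials of $w$. ∎

### 4.1 Degree of the Inner Level

**Proposition 1.** *Let $F\in\mathcal N$, $\epsilon\in(0,1/4]$, $h=F+\epsilon$ and $\ell=\ln(1/\epsilon)$.*

1. *Under Assumption 1, the output of Procedure 1 satisfies $P,\ B-P,\ Ph-1\in Q_D$, with $D\le C\ell$ and $\ln(2B)\le C\ell^2$.*
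2. *If $S$ is compact, there are $P$ and $B\ge1$ such that $P,\ B-P,\ Ph-1\in T_D$, with $D\le C$ and $\ln(2B)\le C\ell$.*

*Proof.* See Appendix A.1. ∎

### 4.2 Degree of the Outer Level

**Proposition 2.** *Let $\deg h\le d$, $B\ge1$ and $\epsilon\in(0,1]$. Suppose that $P$, $B-P$, $Ph-1$ and $1-4h^2$ all lie in $Q_D$. Then $h+\epsilon\in Q_r$ for every*

$$
r\ge D+12\,d\,\epsilon^{-1/2}\ln(2B).
$$

*Proof.* See Appendix A.2. ∎

The degeneracy of the constraints enters this bound only through $D$ and $\ln B$. This is why it cannot affect the exponent of the rate.

### 4.3 Error of the Hierarchy

**Theorem 1.** *Let $d\ge1$. There is $C=C(g,d)$ such that the following hold for all $f$ of degree at most $d$ and all $r\ge C$.*

1. *Under Assumption 1, $e_r^Q(f)\le C\|f\|\,\ln^4r/r^2$.*
2. *If $S$ is compact, $e_r^T(f)\le C\|f\|\,\ln^2r/r^2$.*

*Proof.* We may assume $\|f\|=1$. Since $S$ lies in the unit ball, $|f^*|\le1$. Thus $F=(f-f^*)/8$ lies in $\mathcal N$ and $\|F\|\le1/4$. For $\epsilon\le1/4$ we get $\|4h^2\|\le1$, so $1-4h^2\in Q_C$ by Lemma 3. The same holds for $T$.

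Put $a=2$ in part 1 and $a=1$ in part 2. By Propositions 1 and 2, $F+2\epsilon$ has a certificate of degree at most $C_2\,\epsilon^{-1/2}\ln^a(1/\epsilon)$, for some $C_2\ge1$. Choose

$$
\epsilon=\big(2^aC_2\ln^ar/r\big)^2 .
$$

For $r\ge C$ we have $\epsilon\le1/4$ and $\ln(1/\epsilon)\le2\ln r$, so the degree is at most $r$. The error is then at most $16\epsilon$. ∎

## 5 Convergence under a Constraint Qualification

The logarithms in Theorem 1 disappear when the constraints are regular. In that case a multiplier with a fixed penalty suffices.

**Assumption 2 (LICQ).** At every $x\in S$, the gradients $\nabla g_i(x)$ of the constraints with $g_i(x)=0$ are linearly independent.

Consider (3) with $\delta=0$, and its augmented Lagrangian with multiplier estimate $\mu$ and penalty $\beta$. Minimizing over the slack $z\ge0$ gives the updated multiplier $\max\{0,\mu_i-\beta g_i\}$. We use this update as a function of $x$.

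**Proposition 3.** *Suppose Assumption 2 holds. For every $F\in\mathcal N$ there are $C$-Lipschitz functions $\lambda_i:\{|x|\le2\}\to[0,C]$ such that*

$$
F(x)\ge\sum_{i=1}^m\lambda_i(x)g_i(x)\qquad\text{for all }|x|\le2. \tag{6}
$$

*Proof.* See Appendix B.1. ∎

Smoothing the $\lambda_i$ turns them into sums of squares and leaves a small residual. The next result absorbs that residual at no logarithmic cost.

**Proposition 4.** *Let $E\in\mathbb R[x]$ have degree at most $N$, where $N\ge1$, and suppose $|E|\le1$ on the unit ball. Then $2^{n+1}+E=s_0+(1-|x|^2)s_1$, with $s_0,s_1\in\Sigma$ of degree at most $4N$.*

*Proof.* See Appendix B.2. ∎

**Theorem 2.** *Suppose Assumptions 1 and 2 hold, and let $d\ge1$. There is $C=C(g,d)$ such that $e_r^Q(f)\le C\|f\|/r^2$ for all $f$ of degree at most $d$ and all $r\ge C$.*

*Proof.* See Appendix B.3. ∎

## 6 Examples

### 6.1 A Degenerate Description of a Convex Set

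Consider the problem of minimizing $f=t$ over $(t,x,y)\in\mathbb R^3$ subject to

$$
g_1=x\ge0,\quad g_2=y\ge0,\quad g_3=t\,(t^6+xy)\ge0,\quad g_4=4-t^2-x^2-y^2\ge0. \tag{7}
$$

The feasible set is the part of the ball of radius 2 in the nonnegative orthant. Thus $f^*=0$, and $g_4$ makes $Q$ Archimedean.

**Theorem 3.** *For problem (7) and all sufficiently large $r$,*

$$
e_r^T(f)\ge10^{-2}\,\frac{\ln^2r}{r^2},\qquad e_r^Q(f)\ge10^{-4}\,\frac{\ln^4r}{r^2}.
$$

*Proof.* See Appendix C. ∎

Both parts of Theorem 1 are therefore attained up to constants. The term $t^6$ forces a large multiplier just outside $S$, which costs the first factor $\ln^2r$. The product $xy$ is available in $T$ but not in $Q$, which costs the second.

### 6.2 The Hypercube and the Simplex

The hypercube with $g_i=1-x_i^2$ satisfies Assumptions 1 and 2. So does the simplex with constraints $x_i\ge0$ and $1-\sum_ix_i\ge0$. Theorem 2 gives $e_r^Q=O(1/r^2)$ on both sets. This is the rate that [LS23, Slo22] obtain with the larger cone $T_r$.

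## 7 Conclusion

We determined the worst-case convergence rates of the moment-SOS hierarchies. They are $\ln^4r/r^2$ for the quadratic module and $\ln^2r/r^2$ for the preordering. The upper bounds come from handling products with a slack at an inner level and denominators with a multiplier at an outer level. For regular constraints, a fixed penalty gives the rate $1/r^2$. Two questions remain: whether that last rate is optimal under LICQ, and how large the constants in Theorem 1 must be.

## A Additional Proofs in Section 4

### A.1 Proof of Proposition 1

We first show that $W$ makes products of the relaxed constraints available in $Q$. Write $g_I^\delta=\prod_{i\in I}(g_i+\delta)$.

**Lemma 4.** *Suppose Assumption 1 holds. There is $\nu=\nu(m)$ such that, for every $J\ge1$, the polynomial $W$ of Procedure 1 satisfies*

$$
W-1\in\Sigma,\qquad \deg W\le CJ,\qquad \ln\|W\|\le CJ^2,\qquad Wg_I^\delta\in Q_{CJ}\quad\forall I\subseteq[m].
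$$

*Proof.* The polynomial $W$ is a product of $(2\nu+3)mJ$ factors $a_j(g_i)$. Each factor lies in $1+\Sigma$, has degree at most $C$, and has norm at most $1+16^J$. This gives the first three claims.

Write $U_i=U(g_i)$ and $V_i=V(g_i)$. By Lemma 2, the univariate polynomials $2(y+\delta)V-\delta U$ and $2\delta U-(y+\delta)V$ are nonnegative on $[0,1]$. Apply (F4) and substitute $y=g_i$. Since $1-g_i\in Q_C$ by Lemma 3,

$$
2(g_i+\delta)V_i-\delta U_i\in Q_{CJ},\qquad 2\delta U_i-(g_i+\delta)V_i\in Q_{CJ}. \tag{8}
$$

Next, take new variables $v_1,\dots,v_m$. The quadratic module generated by the polynomials $v_i-\frac12$ and $2-v_i$ contains

$$
\tfrac32\big(v_i-\tfrac12\big)(2-v_i)=\big(v_i-\tfrac12\big)(2-v_i)^2+(2-v_i)\big(v_i-\tfrac12\big)^2 .
$$

It therefore contains $4-v_i^2=(v_i-\frac12)(2-v_i)+\frac52(2-v_i)$ and is Archimedean. The monomial $\prod_{i\in I}v_i$ is positive on $[\frac12,2]^m$, so (F1) gives

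$$
\prod_{i\in I}v_i=\tau_0(v)+\sum_{i=1}^m\tau_i(v)\big(v_i-\tfrac12\big)+\sum_{i=1}^m\tau_i'(v)(2-v_i), \tag{9}
$$

where the $\tau$'s are sums of squares. Choose $\nu$ so that their degrees are at most $2\nu$ for every $I$.

Substitute $v_i=(g_i+\delta)V_i/(\delta U_i)$ in (9), and multiply by $\bar U^{2\nu+2}$, where $\bar U=\prod_iU_i$. Each $\bar U^{2\nu}\tau(v)$ is a sum of squares of polynomials in $x$, of degree at most $CJ$. Each of $\bar U^2(v_i-\frac12)$ and $\bar U^2(2-v_i)$ is a positive multiple of $\bar U^2/U_i\in\Sigma$ times a polynomial in (8). Hence $\bar U^{2\nu+2}\prod_{i\in I}v_i\in Q_{CJ}$. Multiplying by

$$
\delta^{|I|}\prod_{i\in I}U_i\prod_{i\notin I}V_i\in\Sigma
$$

gives $Wg_I^\delta\in Q_{CJ}$. ∎

*Proof of part 1.* Let $q^\delta=\sum_Iq_Ig_I^\delta$. By (2),

$$
p^\delta h-q^\delta=\epsilon^{2k}+E,\qquad E=(p^\delta-p)h-(q^\delta-q).
$$

We have $\deg E\le C$. There is also a constant $C_1$ such that $\|E\|\le C_1\delta$ for all $\delta\in(0,1]$, and this is the constant used in Procedure 1. The choice of $J$ gives $J\le C\ell$ and $\|E\|\le\epsilon^{2k}/2$. By Lemma 3,

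$$
G:=p^\delta h-q^\delta-\epsilon^{2k}/2=\epsilon^{2k}/2+E\in Q_C .
$$

Lemma 4 gives $Wp^\delta,\,Wq^\delta\in Q_{CJ}$. Therefore $P\in Q_{CJ}$, and

$$
Ph-1=2\epsilon^{-2k}\big(WG+Wq^\delta\big)+(W-1)\in Q_{CJ}.
$$

Finally, $\deg P\le CJ$ and $\ln\|P\|\le C\ell^2$. Lemma 3 gives $B-P\in Q_{CJ}$. ∎

*Proof of part 2.* Take $P=\epsilon^{-2k}p$ and $B=\max\{1,\|P\|\}\le C\epsilon^{-2k}$. Then $P\in T_C$, and $Ph-1=\epsilon^{-2k}q\in T_C$. Lemma 3, applied to $T$, gives $B-P\in T_C$. ∎

### A.2 Proof of Proposition 2

Identity (5) holds because its last two terms add up to $\varphi_0(h)-Ph\sigma(h)$. We show that $\varphi_0$ and $\varphi_1$ are nonnegative on $\mathbb R$. Note that $\sigma\ge0$ and $\omega\ge1/2$.

Clearly $\varphi_0(t)\ge0$ for $t\ge-\epsilon$. Let $t=-s$ with $s>\epsilon$. The formula for $\mathrm{Ch}_N$ outside $[-1,1]$ gives $\mathrm{Ch}_N(1+2s)\ge\frac12(1+2\sqrt s)^N$. Also $(1+2\sqrt s)^2\ge4s$, and $1+2\sqrt\epsilon\ge e^{\sqrt\epsilon}$ because $\epsilon\le1$. Thus

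$$
\mathrm{Ch}_N(1+2s)^2\ge s\,(1+2\sqrt\epsilon)^{2N-2}\ge s\,e^{(2N-2)\sqrt\epsilon}\ge2Bs .
$$

So $\sigma(t)\omega(t)\ge s$, and $\varphi_0(t)\ge0$.

For $\varphi_1$ there are three cases.

- If $t\le0$, then $\varphi_1(t)\ge\varphi_0(t)\ge0$.
- If $0\le t\le1$, then $B\sigma(t)\le1$, so $\varphi_1(t)\ge\epsilon$.
- If $t\ge1$, then $\omega(t)\ge4^jt/2\ge Bt$, so $\varphi_1(t)\ge t+\epsilon$.

By (F4), $\varphi_0(h)$ and $\varphi_1(h)$ are sums of squares of degree at most $2(N+j)d$. Moreover,

$$
Ph-\omega(h)=(Ph-1)+\tfrac12(1-4h^2)\sum_{i=0}^{j-1}(2h)^{2i}\in Q_{D+2jd}.
$$

Hence all three terms of (5) lie in $Q_{D+2(N+j)d}$. Since $\ln(2B)\ge\ln2$ and $\epsilon\le1$, we have $N+j\le6\,\epsilon^{-1/2}\ln(2B)$. ∎

## B Additional Proofs in Section 5

### B.1 Proof of Proposition 3

We first construct multipliers on a small open ball around each point $\bar x$ with $|\bar x|\le2$. The ball and all bounds will be independent of $F\in\mathcal N$.

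Suppose $\bar x\notin S$. Then some $g_i$ is at most a negative constant near $\bar x$. Take $\lambda_i$ to be a sufficiently large constant and the other multipliers zero. Inequality (6) then holds near $\bar x$.

Suppose $\bar x\in S$, and relabel so that the active constraints are $g_1,\dots,g_a$. By LICQ, they extend to smooth local coordinates $u=(u_1,\dots,u_n)$ centered at $\bar x$, with $u_i=g_i$ for $i\le a$. Choose a closed coordinate cube centered at $0$ on which the inactive constraints are positive. Let $\tilde F$ be $F$ in these coordinates. Then $\tilde F(u)\ge0$ at all points of the cube with $u_1,\dots,u_a\ge0$.

Choose $\beta$ so that the Hessian of $\tilde F$ has norm at most $2\beta$ on the cube, for all $F\in\mathcal N$. Define

$$
\lambda_i(u)=\max\{0,\ \partial_i\tilde F(u)-\beta u_i\}\quad(i\le a),\qquad\lambda_i=0\quad(i>a).
$$

These functions are uniformly bounded and uniformly Lipschitz.

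Fix $u$ in the cube, and let $A=\{i\le a:\lambda_i(u)>0\text{ or }u_i<0\}$. Obtain the slack point $z$ from $u$ by setting the coordinates in $A$ to zero. Then $z$ lies in the cube and is feasible. By Taylor's theorem,

$$
0\le\tilde F(z)\le\tilde F(u)-\sum_{i\in A}\big(\partial_i\tilde F(u)-\beta u_i\big)u_i .
$$

Consider a summand with $i\in A$. If $\lambda_i>0$, it equals $\lambda_iu_i$. Otherwise both of its factors are nonpositive, so it is at least $0=\lambda_iu_i$. Since $\lambda_i=0$ outside $A$, inequality (6) holds near $\bar x$.

Finally, cover $\{|x|\le2\}$ by finitely many of these balls, and combine the local multipliers with a smooth partition of unity. Inequality (6) is linear in $\lambda$, so it is preserved. The bounds and the Lipschitz property are preserved as well. ∎

### B.2 Proof of Proposition 4

Add a slack variable $x_0$ for the ball constraint, and regard $E$ as a function on the unit sphere of points $u=(x,x_0)\in\mathbb R^{n+1}$. Integrals below use the uniform probability measure on this sphere.

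Let $\mathcal P_j$ be the space of restrictions to the sphere of polynomials of degree at most $j$. Let $k_j(u,v)$ be its reproducing kernel, and let

$$
D_j=\dim\mathcal P_j=\binom{n+j}{n}+\binom{n+j-1}{n}.
$$

Rotation invariance gives $\int k_j(u,v)^2\,dv=k_j(u,u)=D_j$. Since $E\cdot k_N(u,\cdot)\in\mathcal P_{2N}$, the reproducing property gives

$$
D_NE(u)=\int E(v)\,k_N(u,v)\,k_{2N}(u,v)\,dv .
$$

Consequently, with both kernels evaluated at $(u,v)$,

$$
\frac{D_N+D_{2N}}2+D_NE(u)=\frac14\int\Big[(1+E(v))(k_N+k_{2N})^2+(1-E(v))(k_N-k_{2N})^2\Big]dv .
$$

The weights $1\pm E(v)$ are nonnegative. The right side therefore has a positive semidefinite Gram matrix, so it is a finite sum of squares of elements of $\mathcal P_{2N}$. Since $D_{2N}\le2^{n+1}D_N$, the same is true of $2^{n+1}+E$.

On the sphere, each element of $\mathcal P_{2N}$ equals $a(x)+x_0b(x)$ with $\deg a,\deg b\le2N$. Averaging its square over the two signs of $x_0$ gives $a^2+(1-|x|^2)b^2$. The resulting identity holds on the unit ball, and hence as an identity of polynomials. ∎

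### B.3 Proof of Theorem 2

As in Theorem 1, assume $\|f\|=1$ and put $F=(f-f^*)/8\in\mathcal N$. For odd $N\ge3$, define

$$
K(w)=\frac1Z\left(\frac{\mathrm{Ch}_N(|w|/3)}{|w|/3}\right)^{2n+2},
$$

where $Z$ is chosen so that $\int_{|w|\le1}K=1$. The function $\mathrm{Ch}_N(s)/s$ is an even polynomial. So $K$ is even, has degree at most $CN$, and is the square of a polynomial in $w$.

For $|s|\le1$ we have $|\mathrm{Ch}_N(s)|=|\sin(N\arcsin s)|$. Thus $|\mathrm{Ch}_N(s)/s|$ is at most $\min\{N,1/|s|\}$, and it is at least $2N/\pi$ when $|s|\le1/N$. It follows that $Z\ge N^{n+2}/C$, and that

$$
\int_{|w|\le1}|w|^2K(w)\,dw\le CN^{-2},\qquad K(w)\le CN^{-2}\quad\text{for }1\le|w|\le3. \tag{10}
$$

For a bounded measurable function $a$, let $(\mathcal Ka)(x)=\int_{|y|\le2}K(x-y)a(y)\,dy$. If $a\ge0$, then $\mathcal Ka$ is a sum of squares of degree at most $CN$. By (10), for $|x|\le1$,

$$
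(\mathcal Ka)(x)=\int_{|w|\le1}K(w)\,a(x+w)\,dw+O(N^{-2}\sup|a|). \tag{11}
$$

Take the $\lambda_i$ from Proposition 3, and put $\lambda_0=F-\sum_{i\ge1}\lambda_ig_i\ge0$. Define $\sigma_i=\mathcal K\lambda_i\in\Sigma$ for $0\le i\le m$. The residual

$$
E=F-\sum_{i=0}^m\sigma_ig_i=(F-\mathcal KF)+\sum_{i=1}^m\big(\mathcal K(\lambda_ig_i)-g_i\,\mathcal K\lambda_i\big)
$$

is a polynomial of degree at most $CN$.

For $|x|,|w|\le1$, we have $F(x+w)-F(x)=\nabla F(x)^\top w+O(|w|^2)$. Since $\lambda_i$ is bounded and Lipschitz, we also have

$$
\lambda_i(x+w)\big(g_i(x+w)-g_i(x)\big)=\lambda_i(x)\nabla g_i(x)^\top w+O(|w|^2).
$$

The terms linear in $w$ integrate to zero against the even kernel $K$. By (10) and (11), $|E|\le CN^{-2}$ on the unit ball.

Proposition 4 and $1-|x|^2\in Q_{r_0}$ now give $CN^{-2}+E\in Q_{CN}$. Therefore $F+CN^{-2}\in Q_{CN}$. Taking the largest odd $N$ with $CN\le r$ proves the theorem. ∎

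## C Additional Proofs in Section 6

We prove Theorem 3 in three steps. Throughout, $r$ is large and $\epsilon\in(0,1/2]$. Suppose that

$$
t+\epsilon=\sum_I\sigma_Ig_I\in T_r, \tag{12}
$$

and write $\sigma_I=|H_I|^2$, where $H_I$ is a vector of real polynomials of degree at most $r$. For each of the two values of $\epsilon$ in the theorem, we derive a contradiction from (12) or from its analogue in $Q_r$. This suffices, because both cones are closed under adding nonnegative constants.

### C.1 A Bound on the Multipliers

On the box $[r^{-2},1]^3\subset S$, we have $g_1,g_2\ge r^{-2}$, $g_3\ge r^{-6}$ and $g_4\ge1$. Every term of (12) is nonnegative there, and their sum is at most 2. Hence $|H_I|^2\le2r^{10}$ on this box.

Let $w\in\mathbb C$ and $s=|w+1|$. Then

$$
|w|+|w^2-1|^{1/2}\le1+s+\sqrt{s^2+2s}=e^{\operatorname{arccosh}(1+s)}\le e^{\sqrt{2s}} .
$$

Map $[r^{-2},1]$ affinely onto $[-1,1]$. A point $\zeta\in\mathbb C$ is sent to some $w$ with $s\le4(|\zeta|+r^{-2})$. By (F5), a polynomial of degree at most $r$ that is bounded by 1 on $[r^{-2},1]$ is bounded by $\exp(3+3r\sqrt{|\zeta|})$ at $\zeta$.

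Apply this in each of the three variables to every unit linear functional of $H_I$. With the Hermitian norm on the left, we obtain

$$
|H_I(-2\epsilon,x,y)|^2\le\mathcal M:=2r^{10}e^{30+10r\sqrt\epsilon}\qquad\text{for complex }|x|,|y|\le r^{-2}. \tag{13}
$$

### C.2 The Preordering

Take $\epsilon=10^{-2}\ln^2r/r^2$, so that $\mathcal M=2e^{30}r^{11}$. Evaluate (12) at $(-2\epsilon,0,0)$. There $g_1=g_2=0$, $g_3=-(2\epsilon)^7$ and $0\le g_4\le4$. Hence

$$
\epsilon\le(2\epsilon)^7\big(\sigma_{\{3\}}+4\sigma_{\{3,4\}}\big)\le5(2\epsilon)^7\mathcal M .
$$

This says $1\le640\,\epsilon^6\mathcal M=O(\ln^{12}r/r)$, which fails for large $r$. ∎

### C.3 The Quadratic Module

Take $\epsilon=10^{-4}\ln^4r/r^2$, and suppose that (12) involves only the generators $g_0,\dots,g_4$. Put

$$
\eta=(2\epsilon)^3,\qquad N=\lfloor\log_{10}r\rfloor,\qquad M=\lfloor N/2\rfloor-1 .
$$

For large $r$, we have $\eta\le r^{-5}$ and $M\ge\frac15\ln r-2\ge0$. Setting $t=-2\epsilon$ in (12) gives an identity in $X=(x,y)$:

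$$
-\epsilon=\sum_{i=0}^4|H_i|^2\gamma_i, \tag{14}
$$

where

$$
\gamma_0=1,\quad \gamma_1=x,\quad \gamma_2=y,\quad \gamma_3=-2\epsilon(\eta^2+xy),\quad \gamma_4=4-4\epsilon^2-x^2-y^2 .
$$

Each $\gamma_i$ has degree at most 2 and norm at most 6.

For $\alpha\in\mathbb Z_+^2$, let $\mu(\alpha)=10^{\alpha_1^2+\alpha_2^2}\eta^{\alpha_1+\alpha_2}$. Let $\chi(\alpha)=-1$ if both entries of $\alpha$ are odd, and $\chi(\alpha)=1$ otherwise. Define a linear functional $L$ on $\mathbb R[x,y]$ by

$$
L(X^\alpha)=\chi(\alpha)\mu(\alpha)\ \text{ if }\alpha_1+\alpha_2\le N,\qquad L(X^\alpha)=0\ \text{ otherwise}.
$$

**Lemma 5.** *If $\deg w\le M$, then $L(w^2\gamma_i)\ge0$ for $i=0,\dots,4$.*

*Proof.* Write $w=\sum_\alpha w_\alpha X^\alpha$. For $\kappa\in\mathbb Z_+^2$ with $\kappa_1+\kappa_2\le2$, put $A_\kappa=\sum_\alpha w_\alpha^2\,\mu(2\alpha+\kappa)$. The polynomial $X^\kappa w^2$ has degree at most $2M+2\le N$, so the truncation of $L$ plays no role. The parallelogram law gives

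$$
\mu(\alpha+\beta+\kappa)=10^{-|\alpha-\beta|^2}\sqrt{\mu(2\alpha+\kappa)\,\mu(2\beta+\kappa)} .
$$

Also $\chi(2\alpha+\kappa)=\chi(\kappa)$, and $\sum_{\xi\in\mathbb Z^2\setminus\{0\}}10^{-|\xi|^2}<\frac12$. Bounding the off-diagonal terms by $2ab\le a^2+b^2$, we get

$$
\big|L(X^\kappa w^2)-\chi(\kappa)A_\kappa\big|\le\tfrac12A_\kappa. \tag{15}
$$

This proves the claim for $i=0,1,2$.

For $i=3$, note that $A_{(1,1)}\ge100\,\eta^2A_0$. By (15),

$$
L\big((\eta^2+xy)w^2\big)\le\big(\tfrac32-50\big)\eta^2A_0\le0 .
$$

For $i=4$, both $A_{(2,0)}$ and $A_{(0,2)}$ are at most $10^{8M+4}\eta^2A_0\le r^{-6}A_0$. By (15), $L(w^2\gamma_4)\ge(2-2\epsilon^2-3r^{-6})A_0\ge0$. ∎

We now apply $L$ to (14). Let $H_i'$ be the part of $H_i$ of degree at most $M$. Lemma 5 gives $L(|H_i'|^2\gamma_i)\ge0$, so it remains to bound $L$ on

$$
R_i=\big(|H_i|^2-|H_i'|^2\big)\gamma_i .
$$

By (13) and Cauchy's estimate, the coefficient vector of a monomial of degree $s$ in $H_i$ has norm at most $\sqrt{\mathcal M}\,r^{2s}$. The polynomial $R_i$ contains only monomials of degree $s>M$. The coefficient of each is at most $6(s+1)^2\mathcal Mr^{2s}$ in absolute value. There are $s+1$ monomials of degree $s$, and on each of them $|L|\le(10^N\eta)^s\le r^{-4s}$. For $r\ge16$, this yields

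$$
|L(R_i)|\le6\mathcal M\sum_{s>M}(s+1)^3r^{-2s}\le6\mathcal M\,r^{-M}.
$$

Since $L(1)=1$ and $10r\sqrt\epsilon=\frac1{10}\ln^2r$, identity (14) implies

$$
\epsilon\le30\,\mathcal M\,r^{-M}\le60\,e^{30}\,r^{12}\exp\!\big(-\tfrac1{10}\ln^2r\big).
$$

The right side decays faster than any power of $r$, whereas $\epsilon\ge r^{-2}$ for large $r$. This contradiction completes the proof of Theorem 3. ∎
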